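\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem*{magnusconjecture}{Magnus's Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title[Magnus's conjecture for one-relator groups with torsion]{Magnus's isomorphism conjecture for one-relator groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
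We prove that a one-relator group with torsion which is not a free product of cyclic groups has a single Nielsen class of generating tuples of minimal size. It follows that Magnus's isomorphism conjecture holds for all one-relator groups with torsion: the group determines its relator, up to inversion and automorphisms of the free group. We also describe the compressed subgroups of these groups. For two generators these are theorems of Pride from 1977. Our results place no restriction on the number of generators or on the exponent.
\end{abstract}

\maketitle

\section{Introduction}

Nielsen proved that any two bases of a finitely generated free group are related by a sequence of elementary moves, each of which inverts an entry, swaps two entries, or multiplies one entry by another. Two $k$-tuples in an arbitrary group are \emph{Nielsen equivalent} if they are related by such a sequence. Equivalently, the homomorphisms from the free group of rank $k$ which they define differ by an automorphism of that free group.

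This paper extends Nielsen's theorem to \emph{one-relator groups with torsion}. These are the groups $G=\gp{X; R^n}$ with $n\geq2$, where $R$ is a non-trivial element of the free group $F(X)$ which is not a proper power. All alphabets are finite, and an element of a free group is \emph{primitive} if it belongs to a basis.

\p{Magnus's conjecture}
Inverting the relator of a one-relator presentation, or applying an automorphism of the free group to it, does not change the group. Magnus conjectured that there are no other coincidences (see \cite{MKS} and \cite[Section~2.8.3]{LNB}).

\begin{magnusconjecture}
If $\gp{X; V}\cong\gp{X; V'}$ then some automorphism of $F(X)$ takes $V'$ to $V^{\pm1}$.
\end{magnusconjecture}

This fails for torsion-free groups. The first counter-examples are due to Zieschang \cite{Zieschang} and McCool--Pietrowski \cite{MP}, and Brunner found a group with infinitely many inequivalent one-relator presentations \cite{Brunner}. Recently, Ionin--Semidetnov gave counter-examples in which all two-generator subgroups are free \cite[Section~5]{IS}. In the positive direction, Kapovich--Schupp proved the conjecture for generic relators \cite{KS}.

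In 1977 Pride proved the conjecture for two-generator one-relator groups with torsion, by classifying their generating pairs \cite{PrideIso}. To our knowledge, the case of more generators has remained open apart from special families of relators. One-relator groups with torsion are hyperbolic, so an algorithm of Dahmani--Guirardel decides whether two of them are isomorphic \cite{DG}, but that algorithm does not say which relators define the same group.

\p{Main results}
We prove Pride's theorem for any number of generators.

\begin{thmletter}\label{thm:A}
Let $G=\gp{x_1,\ldots,x_k; R^n}$ be a one-relator group with torsion, and assume that $R$ is not primitive. Then every generating $k$-tuple of $G$ is Nielsen equivalent to $(x_1,\ldots,x_k)$.
\end{thmletter}

The group $G$ cannot be generated by fewer than $k$ elements. If $R$ is primitive then $G$ is a free product of cyclic groups, and the conclusion can fail (Example~\ref{ex:hyp}). Theorem~\ref{thm:A} yields a complete classification of one-relator groups with torsion.

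\begin{thmletter}\label{thm:B}
Let $G=\gp{X; R^n}$ be a one-relator group with torsion, and let $G'=\gp{X'; (R')^{n'}}$, where $n'\geq1$ and $R'\neq1$ is not a proper power. Then $G'\cong G$ if and only if $n'=n$ and some isomorphism $F(X')\to F(X)$ takes $R'$ to $R^{\pm1}$.

If $R$ is not primitive then every isomorphism $G'\to G$ is induced by an isomorphism $F(X')\to F(X)$ which takes $R'$ to a conjugate of $R^{\pm1}$.
\end{thmletter}

Thus Whitehead's algorithm \cite[Section~I.4]{LS} solves the isomorphism problem for one-relator groups with torsion, and the answer does not depend on the common exponent $n\geq2$. When $R$ is not primitive, every automorphism of $G$ is induced by an automorphism of $F(X)$.

\p{Subgroups and the folk conjecture}
Pride recorded the folk conjecture that one-relator groups with torsion resemble free groups, once allowance is made for their finite subgroups. As evidence, he proved that a two-generator subgroup of such a group is a free product of cyclic groups or is again a one-relator group with torsion \cite{PrideSub}. Logan gave further evidence using JSJ-decompositions \cite{Logan}. Theorem~\ref{thm:A} confirms the folk conjecture for minimal generating tuples, and its proof also extends Pride's subgroup theorem to every rank.

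The \emph{rank} $\rk K$ of a group $K$ is the least size of a generating set. Following Dicks--Ventura \cite{DV}, a finitely generated subgroup $K\leq G$ is \emph{compressed} if it is contained in no subgroup of $G$ of smaller rank. For example, all retracts of $G$ and all two-generator subgroups of $G$ are compressed.

\begin{thmletter}\label{thm:C}
Let $K$ be a compressed subgroup of a one-relator group with torsion $G=\gp{X;R^n}$. Then $K=K_0\ast K_1\ast\cdots\ast K_h$, where $h\geq0$, the groups $K_1,\ldots,K_h$ are finite cyclic, and $K_0$ is the image of a subgroup $H\leq F(X)$ of rank $\rk K-h$. Moreover, one of the following occurs.
\begin{enumerate}
\item The map $H\to K_0$ is an isomorphism, so $K_0$ is free.
\item The subgroup $H$ contains a conjugate $r$ of $R$, and the kernel of $H\to K_0$ is the normal closure of $r^n$ in $H$.
\end{enumerate}
\end{thmletter}

Corollary~\ref{cor:lowrank} applies this to classify the subgroups of $G$ whose rank is at most the primitivity rank of $R$.

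\p{The method}
We represent a generating tuple by a labelled graph, attach loops labelled by $R^n$, and apply Stallings folds \cite{Stallings}. The idea of attaching a relator loop and then deleting part of it comes from Arzhantseva--Ol'shanskii \cite{AO}, and was applied to Nielsen equivalence in \cite{KS}. In place of small cancellation theory we use the dependence theorem of Louder--Wilton \cite{LW22}, who combined it with folding to study subgroups of torsion-free one-relator groups.

Folding all the way to an immersion loses track of the Nielsen class. We therefore stop as soon as two points which occupy the same position in $R$ become identified. Up to that moment the dependence theorem guarantees that the attached loops can be collapsed, and this lets us simplify the graph within its Nielsen class. For $n=2$ the dependence theorem allows one further configuration, which requires a separate argument.

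\p{Overview of the paper}
Section~\ref{sec:complexes} defines the complexes we work with. Section~\ref{sec:dependence} recalls the dependence theorem, with a proof. Section~\ref{sec:two} proves the lemma needed when $n=2$. In Section~\ref{sec:main} we combine these results to prove the Principal Lemma, Lemma~\ref{lem:principal}, and we deduce Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:subgroups} proves Theorem~\ref{thm:C}, and Section~\ref{sec:examples} gives examples.

\section{Complexes over a relator}
\label{sec:complexes}

In this section we fix notation and describe the operations on complexes which are used later. Throughout, $F=F(X)$, the word $R$ is non-empty, cyclically reduced and not a proper power, $n\geq 2$, and $q\colon F\to G=\gp{X;R^n}$ is the quotient map.

\p{Graphs}
Our graphs have directed edges labelled by elements of $X$, and morphisms preserve directions and labels. So every graph maps to the rose $\Omega$ with $\pi_1\Omega=F$. For a connected graph $\Gamma$ with a base vertex we write $\lambda\colon\pi_1\Gamma\to F$ for the induced map, and we put $\rk\Gamma=\rk\pi_1\Gamma$. We write $S$ for the cycle labelled by $R$. The map $S\to\Omega$ is an immersion.

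A \emph{fold} identifies two edges with the same label which have the same initial vertex or the same terminal vertex. Folds are surjective on fundamental groups, immersions are injective on fundamental groups, and every morphism of finite graphs is a sequence of folds followed by an immersion \cite{Stallings}. We often use the fact that an epimorphism between free groups of the same finite rank is an isomorphism.

\p{Complexes}
A \emph{complex} $Y$ consists of a finite connected based graph $\Gamma$, a finite disjoint union of cycles $P$, which may be empty, and morphisms
\[
\Gamma\xleftarrow{\ f\ }P\xrightarrow{\ \sigma\ }S,
\]
where $\sigma$ is a covering map. The components of $P$ are the \emph{cells} of $Y$, and the \emph{degree} of a cell is the degree with which it covers $S$. An element $c\in\pi_1\Gamma$ \emph{represents} a cell if it is freely homotopic to the image of that cell, traversed once in the direction of $R$. If the cell has degree $d$ then $\lambda(c)=r^d$ for a conjugate $r$ of $R$.

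The complex is \emph{reduced} if no two distinct edges of $P$ have the same image under both $f$ and $\sigma$. A \emph{pinch} is a pair of distinct vertices of $P$ which have the same image under both $f$ and $\sigma$.

Two complexes are \emph{equivalent} if there are a bijection between their cells and an isomorphism between the fundamental groups of their graphs, such that the isomorphism commutes with $\lambda$ and takes representatives of each cell to representatives of the corresponding cell. Corresponding cells then have the same degree.

\p{Folding}
We fold a complex by folding $\Gamma$ and composing $f$ with the fold. If the rank of $\Gamma$ does not drop then the result is an equivalent complex.

\begin{lemma}\label{lem:fold}
Applying one fold to a complex with no pinch produces a reduced complex.
\end{lemma}

\begin{proof}
By symmetry we may assume that the folded edges have the same initial vertex. Suppose that two distinct edges of $P$ have the same image in $S$ and in the folded graph. Their images in $\Gamma$ are equal or are the two folded edges, so their initial vertices have the same image in $\Gamma$, as well as in $S$. These vertices are distinct because $\sigma$ is a covering map, so they form a pinch.
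\end{proof}

\p{Lollipops and collapses}
Let $r=gRg^{-1}$ and $d\geq1$. To \emph{attach a lollipop} labelled by $r^d$, we attach at the base vertex of $\Gamma$ a path labelled by a word for $g$, put a new cycle labelled by $R^d$ at its end, and declare this cycle to be a cell. This replaces $\pi_1\Gamma$ by $\pi_1\Gamma\ast\gp{c}$, where $c$ represents the new cell and $\lambda(c)=r^d$. A reduced complex remains reduced.

A \emph{free edge} is an edge of $\Gamma$ with exactly one preimage in $P$. Such an edge does not separate $\Gamma$, because a closed path crosses it exactly once. To \emph{collapse} the cell which crosses a free edge, we delete the edge from $\Gamma$ and the cell from $P$, keeping all vertices of $\Gamma$. A \emph{core} of $Y$ is a complex with no free edges which is obtained from $Y$ by collapses.

\begin{lemma}\label{lem:collapse}
Let $Y_0$, with graph $\Gamma_0$, be obtained from $Y$ by collapsing the cells $C_1,\ldots,C_t$. Fix a spanning tree of $\Gamma_0$. For a vertex $p$ of $P$, let $c_p\in\pi_1\Gamma$ be the loop which follows the tree to $f(p)$, goes once around the cell starting at $p$, and returns through the tree. Then for any choice of vertices $p_j\in C_j$ we have
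\[
\pi_1\Gamma=\pi_1\Gamma_0\ast\gp{c_{p_1}}\ast\cdots\ast\gp{c_{p_t}}.
\]
Hence $Y$ is equivalent to $Y_0$ with $t$ lollipops attached. If $\{p,p'\}$ is a pinch then $\lambda(c_p)$ and $\lambda(c_{p'})$ are positive powers of the same conjugate of $R$.
\end{lemma}

\begin{proof}
When $C_j$ is collapsed, the loop $c_{p_j}$ crosses the deleted edge once and otherwise lies in the graph which remains. So this collapse removes a free factor $\gp{c_{p_j}}$, and the decomposition follows by induction. At a pinch, the loops $c_p$ and $c_{p'}$ use the same path in the tree, and they read powers of the same cyclic permutation of $R$.
\end{proof}

\section{The dependence theorem}
\label{sec:dependence}

The results of this section are known. We include a proof of Proposition~\ref{prop:dependence}, following Louder--Wilton \cite{LW22}, because Section~\ref{sec:two} uses the objects which appear in it.

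\p{Ordering lines}
The subgroup $\gp{R}$ is a maximal cyclic subgroup of $F$, so the following result \cite{ADS} applies to it.

\begin{proposition}[Antol\'in--Dicks--\v{S}uni\'c]\label{prop:order}
If $C$ is a maximal cyclic subgroup of a free group $F$ then the set of cosets $F/C$ has a total order which is invariant under the left action of $F$.
\end{proposition}

Let $T$ be the universal cover of $\Omega$, with vertex set $F$, and let $\widetilde S=S\times_\Omega T$. We call the components of $\widetilde S$ \emph{lines}. Each line embeds in $T$, and the set of lines is isomorphic to $F/\gp{R}$ as an $F$-set. We fix an $F$-invariant total order on the lines.

For distinct vertices $s,s'$ of $S$ and a vertex $x$ of $T$, the vertices $(s,x)$ and $(s',x)$ lie on distinct lines. We write $s<s'$ if the first line is below the second. By invariance this does not depend on $x$. In the same way we order the edges of $S$ with any given label. On the edges with a given label, both the initial vertex map and the terminal vertex map are strictly increasing. These orders form a \emph{stacking} in the sense of \cite{LW17}.

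\p{Fibres}
Let $Y$ be a complex with at least one cell, and let $D$ be the sum of the degrees of its cells. The \emph{pushout} $U$ of $Y$ is the connected graph obtained from $\Gamma\sqcup S$ by identifying $f(p)$ with $\sigma(p)$ for every vertex and edge $p$ of $P$. The map $\Gamma\to\Omega$ factors through $U$.

For a vertex or edge $x$ of $U$, the \emph{fibre} $W_x$ is the following unlabelled bipartite graph. Its \emph{$\Gamma$-nodes} are the preimages of $x$ in $\Gamma$, and its \emph{$S$-nodes} are the preimages of $x$ in $S$. For each preimage $p$ of $x$ in $P$ it has one edge, which joins $f(p)$ to $\sigma(p)$. Each fibre is connected, and each $S$-node has valence $D$. The complex is reduced exactly when no edge fibre has multiple edges. A pinch is a cycle of length two in a vertex fibre, and a free edge is a $\Gamma$-node of valence one in an edge fibre.

If an edge $e$ of $U$ has initial vertex $u$ then taking initial vertices defines a map of graphs $W_e\to W_u$. This map is strictly increasing on $S$-nodes, and it is injective on edges because $P\to\Omega$ is an immersion. The same holds for terminal vertices.

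Summing over the vertices $u$ and edges $e$ of $U$, we have
\[
\sum_u\chi(W_u)-\sum_e\chi(W_e)=\chi(\Gamma)+\chi(S)-\chi(P)=\chi(\Gamma).
\]
In terms of first Betti numbers this reads
\begin{equation}\label{eq:euler}
\rk\Gamma-\rk U=\sum_u b_1(W_u)-\sum_e b_1(W_e).
\end{equation}

\begin{proposition}[Louder--Wilton]\label{prop:dependence}
If $Y$ is a reduced complex with at least one cell and no free edges then $\rk\Gamma\geq\rk U+D-1$.
\end{proposition}

\begin{proof}
For an $S$-node $s$ of $W_x$, let $W_x^{<s}$ be the subgraph spanned by all the $\Gamma$-nodes together with the $S$-nodes below $s$. Let $a(s)$ be $D$ minus the number of components of $W_x^{<s}$ adjacent to $s$. This is the increase in $b_1$ when $s$ and its edges are added to $W_x^{<s}$. Hence $b_1(W_x)$ is the sum of $a(s)$ over the $S$-nodes of $W_x$.

Let $s$ be an edge of $S$ with an endpoint $y$, and let $W_e\to W_u$ be the corresponding map of fibres. It takes the $D$ edges at $s$ bijectively to those at $y$, and it takes $W_e^{<s}$ into $W_u^{<y}$. Therefore $a(y)\geq a(s)$. If $s$ and $s'$ are the edges of $S$ on either side of $y$, it follows that
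\[
a(y)\geq\tfrac12\big(a(s)+a(s')\big)+\tfrac12\,|a(s)-a(s')|.
\]
We sum this around the cycle $S$ and apply \eqref{eq:euler} to obtain
\[
\rk\Gamma-\rk U\geq\max_s a(s)-\min_s a(s),
\]
where $s$ ranges over the edges of $S$. This proves the result if $D=1$, so assume that $D\geq2$.

Take an edge fibre $W_e$ which contains an $S$-node. Its lowest $S$-node has $a(s)=0$, as $Y$ is reduced. Everything so far remains true if we reverse the order on lines. It is therefore enough to find an $S$-node of $W_e$ with $a(s)=D-1$ for one of the two orders.

The graph $W_e$ is simple and all its nodes have valence at least two. So an end block $B$ of $W_e$ is $2$-connected and contains at most one cut node of $W_e$. It contains at least two $S$-nodes, so its highest and lowest $S$-nodes are not both cut nodes. After reversing the order if necessary, the highest $S$-node $s$ of $B$ is not a cut node. All neighbours of $s$ then lie in the connected subgraph $B\setminus\{s\}$ of $W_e^{<s}$, and so $a(s)=D-1$.
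\end{proof}

\section{Cells of degree two}
\label{sec:two}

In this section we prove Lemma~\ref{lem:two}, which is needed only when $n=2$. It produces a free edge in a situation where Proposition~\ref{prop:dependence} falls short by one. The idea is that a cycle which meets several lines cannot have, as a consequence, a cycle which meets only one.

\begin{lemma}\label{lem:two}
Let $Y$ be a reduced complex with exactly one cell, of degree two. Assume that
\begin{enumerate}
\item[(i)] the cell is represented by a primitive element of $\pi_1\Gamma$, and
\item[(ii)] every subgroup of $F$ which contains $\lambda(\pi_1\Gamma)$ has rank at least $\rk\Gamma-1$.
\end{enumerate}
If $Y$ has a pinch then $Y$ is equivalent to a reduced complex which has both a pinch and a free edge.
\end{lemma}

\begin{proof}
\emph{Step 1: the first cycle in a fibre.}
Choose a basis of $\pi_1\Gamma$ containing a representative of the cell. This gives a complex $Y_1$, consisting of a wedge of cycles with one lollipop attached, and a morphism $\Gamma_1\to\Gamma$ which commutes with the maps from $P$ and is an isomorphism on fundamental groups. Factor this morphism as a sequence of folds $\Gamma_1\to\cdots\to\Gamma_N$ followed by an immersion. Each fold is a homotopy equivalence. The immersion is surjective on fundamental groups, so it is an embedding. The resulting complexes $Y_j$ are equivalent to $Y$, they are reduced because they map to $Y$, and $Y_N$ has a pinch.

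The cell of $Y_1$ is embedded, so every fibre of $Y_1$ is a tree. This is not true of $Y_N$. Let $Y_i$ be the first complex in the sequence with a fibre which is not a tree. The fold $\Gamma_{i-1}\to\Gamma_i$ identifies two edges $e_1,e_2$, say with the same initial vertex. Its effect on the disjoint union of the edge fibres is to identify the nodes $e_1$ and $e_2$. Its effect on the disjoint union of the vertex fibres is also to identify two nodes.

The nodes $e_1$ and $e_2$ lie in different fibres of $Y_{i-1}$. Otherwise the initial vertex map would send an embedded path between them to a non-trivial closed path in a tree with no repeated edge. Hence all edge fibres of $Y_i$ are trees, and the vertex fibres of $Y_i$ contain exactly one embedded cycle $\gamma$ between them. An edge fibre which contains an $S$-node has a leaf, and this leaf is a $\Gamma$-node because $S$-nodes have valence two. So $Y_i$ has a free edge.

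If $\gamma$ has length two then $Y_i$ has a pinch, and we are done. We assume instead that $\gamma$ passes through $S$-nodes $s_1<\cdots<s_l$ with $l\geq2$, and we find a contradiction.

\emph{Step 2: the pinch is a consequence of $\gamma$.}
Let $M_j$ be the double mapping cylinder of $\Gamma_j\leftarrow P\to S$. This is a graph of spaces over the pushout $U_j$, and its vertex and edge spaces are the fibres. By van Kampen's theorem, $\pi_1M_i/\ncl{\gamma}\cong\pi_1U_i$. By \eqref{eq:euler} we have $\rk U_i=\rk\Gamma-1$. By (ii) the image of $\pi_1U_i$ in $F$ has at least this rank, so $\pi_1U_i\to F$ is injective. The map $M_i\to M_N$ is a homotopy equivalence, because $\Gamma_i\to\Gamma_N$ is. Therefore the kernel of $\pi_1M_N\to F$ is the normal closure of the image of $\gamma$.

A pinch of $Y_N$ gives a loop $\delta$ in a vertex fibre, passing through a single $S$-node $s_0$. This loop maps to a point of $\Omega$. Hence it is freely homotopic in $M_N$ to a product of conjugates of $\gamma^{\pm1}$.

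\emph{Step 3: lifting to $T$.}
Since $\sigma$ has degree two, $M_N$ is obtained from $\Gamma_N$ by attaching one $1$-cell for each vertex of $S$, which we call a \emph{rung}, and one square for each edge of $S$. Two sides of each square are rungs. The other two are edges of $\Gamma_N$, and they are distinct because $Y_N$ is reduced. The loop $\delta$ is the rung $s_0$, and the image of $\gamma$ consists of the rungs $s_1,\ldots,s_l$.

In the covering space $M_N\times_\Omega T$, the rungs and squares correspond to the vertices and edges of $\widetilde S$. By Step~2, the lift $(s_0,1)$ of $\delta$ is homologous modulo $2$ to a sum of lifts of $\gamma$. So there are a finite set $A\subset F$ and a finite set $Z$ of edges of $\widetilde S$ such that the sum of the squares corresponding to $Z$ has boundary
\begin{equation}\label{eq:boundary}
(s_0,1)+\sum_{x\in A}\sum_{j=1}^l(s_j,x)
\end{equation}
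modulo $2$. Considering first the rungs and then the other sides of the squares, we obtain two facts.
\begin{enumerate}
\item[(a)] As a $1$-chain in $\widetilde S$ modulo $2$, the set $Z$ has boundary \eqref{eq:boundary}.
\item[(b)] No edge of $T$ is the image of exactly one edge of $Z$.
\end{enumerate}

\emph{Step 4: an extreme line.}
Let $\mathcal L$ be the finite set of lines which contain $(s_0,1)$, or an edge of $Z$, or a vertex $(s_j,x)$ with $x\in A$ and $1\leq j\leq l$. A boundary has an even number of vertices, so $A$ is non-empty. As $l\geq2$, the set $\mathcal L$ contains at least two lines. Hence its highest line or its lowest line does not contain $(s_0,1)$. The two cases are symmetric, so suppose that this holds for the highest line $\Lambda$.

Each of the vertices $(s_j,x)$ above which lies on $\Lambda$ has $j=l$, since otherwise $(s_l,x)$ would lie on a higher line. By (a), these vertices are exactly the endpoints of the segments which make up $Z\cap\Lambda$. In particular $Z\cap\Lambda$ is non-empty, because $\Lambda\in\mathcal L$. Each of its segments has both endpoints over $s_l$, and so maps onto $S$. Thus $Z\cap\Lambda$ contains an edge $(s,y)$ such that $s$ is the lowest edge of $S$ with its label. Any other edge of $Z$ over $y$ would lie on a line above $\Lambda$, so there is none. This contradicts (b).
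\end{proof}

\section{The generating tuples of one-relator groups with torsion}
\label{sec:main}

In this section we prove the Principal Lemma, and then Theorems~\ref{thm:A} and~\ref{thm:B}. The same lemma will give Theorem~\ref{thm:C}, so we work with an arbitrary compressed subgroup $K\leq G$. Write $\rho=\rk K$, let $E$ be a free group of rank $\rho$, and let $\phi\colon E\to K$ be an epimorphism.

\subsection{Models}

From now on every cell has degree at most $n$. A cell is \emph{full} if it has degree $n$, and \emph{short} otherwise. For a complex $Y$, let $m(Y)$ be the number of full cells, and let $E(Y)$ be the quotient of $\pi_1\Gamma$ by the normal closure of the representatives of the full cells. The map $q\lambda$ induces a homomorphism $E(Y)\to G$.

A \emph{model} of $\phi$ is a reduced complex $Y$ such that $\rk\Gamma=\rho+m(Y)$ and such that $\phi$ factors as $E\to E(Y)\to G$, where the first map is an isomorphism.

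A wedge of $\rho$ cycles, labelled by words for the images of a basis of $E$, is a model with no cells. A reduced complex which is equivalent to a model is a model. Attaching a lollipop of degree $n$ to a model gives a model.

\begin{lemma}\label{lem:core}
Let $Y$ be a reduced complex with $q\lambda(\pi_1\Gamma)=K$. Then $\rk\Gamma\geq\rho+m(Y)$. If $Y$ is a model and $Y_0$ is a core of $Y$ then one of the following occurs.
\begin{enumerate}
\item $Y_0$ has no cells.
\item $Y_0$ has exactly one cell, of degree one.
\item $n=2$, and $Y_0$ has exactly one cell, of degree two. Moreover, $Y_0$ satisfies conditions (i) and (ii) of Lemma~\ref{lem:two}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ be a core of $Y$, with graph $\Gamma_0$. Put $m=m(Y)$ and $m_0=m(Y_0)$, and let $h$ be the number of short cells which were collapsed. Then
\[
\rk\Gamma_0=\rk\Gamma-(m-m_0)-h.
\]
Representatives of full cells are trivial in $G$. So, by Lemma~\ref{lem:collapse}, $K$ is generated by $q\lambda(\pi_1\Gamma_0)$ and $h$ further elements. As $K$ is compressed,
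\begin{equation}\label{eq:overgroup}
\rk J\geq\rho-h\qquad\text{whenever}\qquad\lambda(\pi_1\Gamma_0)\leq J\leq F.
\end{equation}

If $Y_0$ has no cells then \eqref{eq:overgroup} gives $\rk\Gamma_0\geq\rho-h$, and so $\rk\Gamma\geq\rho+m$. Otherwise, let $U$ be the pushout of $Y_0$ and let $D$ be the sum of the degrees of the cells of $Y_0$. Then $\rk U\geq\rho-h$ by \eqref{eq:overgroup}, and Proposition~\ref{prop:dependence} gives
\[
\rk\Gamma-m-\rho\geq(D-m_0)-1.
\]
Each full cell of $Y_0$ contributes $n-1\geq1$ to $D-m_0$, and each short cell contributes its degree. So the right-hand side is non-negative, which proves the first assertion. For a model it must be zero. Then $Y_0$ has just one cell, and either this cell has degree one, or it is full and $n=2$.

In the last case $\rk\Gamma_0-1=\rho-h$, so condition (ii) is \eqref{eq:overgroup}. Let $c\in\pi_1\Gamma_0$ represent the cell. By Lemma~\ref{lem:collapse}, $\pi_1\Gamma_0/\ncl{c}$ is a free factor of $E(Y)\cong E$, so it is free. A non-trivial relator which defines a free group is primitive \cite[Proposition~II.5.10]{LS}, and this gives condition (i).
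\end{proof}

\begin{lemma}\label{lem:standard}
Every model $Y$ is equivalent to a complex obtained by attaching lollipops to a reduced complex $B$, where $B$ has either no cells or a single cell of degree one. Accordingly,
\begin{equation}\label{eq:standard}
\pi_1\Gamma=L\ast\gp{c_1}\ast\cdots\ast\gp{c_t},
\end{equation}
where $L$ is the fundamental group of the graph of $B$, the $c_j$ represent the lollipop cells, and the cell of $B$, if there is one, is represented by some $v\in L$.

Given a pinch of $Y$ whose vertices lie in different cells, we may arrange that $\lambda$ sends the representatives of these two cells to positive powers of the same conjugate of $R$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:collapse} to a core $Y_0$, representing every cell by a loop $c_p$ and using the vertices of the given pinch for the two cells concerned. In the first two cases of Lemma~\ref{lem:core} we take $B=Y_0$. In the third case the representative $c$ of the cell of $Y_0$ is primitive, so $\pi_1\Gamma_0=L\ast\gp{c}$ for some $L$. We then include $c$ among the $c_j$, and take $B$ to be a wedge of cycles labelled by the images of a basis of $L$.
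\end{proof}

By \eqref{eq:standard}, a basis of $L$ together with those $c_j$ which represent short cells gives a basis of $E(Y)\cong E$. In particular, a model has at most $\rho+1$ short cells. We call a model of $\phi$ \emph{maximal} if no model of $\phi$ has more short cells. Maximal models therefore exist.

\subsection{The proof of the Principal Lemma}

We first determine which pinches can occur in a maximal model.

\begin{lemma}\label{lem:pinch}
In a maximal model, the two vertices of a pinch lie in different cells, and at least one of these cells is full.
\end{lemma}

\begin{proof}
Suppose that both vertices lie in one cell $C$ of the maximal model $Y$. They divide $C$ into two arcs. Identifying the endpoints of each arc gives two cycles $C'$ and $C''$, each of which covers $S$ and maps to $\Gamma$. Their degrees add up to the degree of $C$, so both are less than $n$.

If $C$ is short then we replace it by the two cells $C'$ and $C''$. This does not change the edges of $P$ or their images, so the complex remains reduced. It is a model with more short cells, which is a contradiction.

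Now let $C$ be full. We claim that, after passing to an equivalent model, we may assume that $C$ crosses a free edge and still contains a pinch. Collapse $Y$ to a core. If $C$ is collapsed along the way, we take the complex just before that collapse. If $C$ survives in the core then we are in the third case of Lemma~\ref{lem:core}, and we apply Lemma~\ref{lem:two} to the core. In either case we restore the cells already collapsed as lollipops, by Lemma~\ref{lem:collapse}. This proves the claim.

Let $e$ be the free edge. Exactly one of $C'$ and $C''$ crosses $e$, say $C''$. Delete $e$ from $\Gamma$ and replace $C$ by $C'$, to obtain a reduced complex $Y'$. We have $\pi_1\Gamma=\pi_1(\Gamma\setminus e)\ast\gp{c}$, where $c$ represents $C$, and all other cells of $Y$ avoid $e$. So inclusion induces an isomorphism $E(Y')\to E(Y)$. Both the rank of the graph and the number of full cells have dropped by one. Hence $Y'$ is a model of $\phi$ with more short cells, which is again a contradiction.

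Finally, suppose that the vertices lie in two different short cells. Choose the decomposition \eqref{eq:standard} so that $\lambda$ sends their representatives to powers of the same conjugate $r$ of $R$. The group $K$ is generated by $\rho$ elements, namely the images of a basis of $L$ and of the $c_j$ which represent short cells. If both representatives are among the $c_j$ then we replace these two generators by $q(r)$. If one of them is $v$ then $r=\lambda(v)\in\lambda(L)$, and we omit the other. Either way $K$ lies in a subgroup generated by $\rho-1$ elements, although $K$ is compressed.
\end{proof}

Suppose that the degree of every cell of $Y$ divides $n$. We write $Q(Y)$ for the quotient of $\pi_1\Gamma$ by the relations $c^{n/d}=1$, one for each cell, where $c$ represents the cell and $d$ is its degree. The map $q\lambda$ factors through $Q(Y)$.

\begin{lemma}[Principal Lemma]\label{lem:principal}
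Let $Y$ be a maximal model of $\phi$ in which the degree of every cell divides $n$. Then the following hold.
\begin{enumerate}
\item There is a model of $\phi$ whose map $\lambda$ is injective and has image $\lambda(\pi_1\Gamma)$.
\item The kernel of $\lambda\colon\pi_1\Gamma\to F$ has trivial image in $Q(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m(Y)$. The hypotheses and conclusions are unchanged on passing to an equivalent model. There is nothing to prove if $\lambda$ is injective, so assume that it is not.

Then $\Gamma\to\Omega$ is not an immersion, so a fold is available. If $Y$ has no pinch then the folded complex is reduced, by Lemma~\ref{lem:fold}. Its graph has rank at least $\rho+m(Y)$, by Lemma~\ref{lem:core}, so the rank has not dropped. Thus the folded complex is an equivalent model with fewer edges. Repeating this, we may assume that $Y$ has a pinch.

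By Lemma~\ref{lem:pinch}, the pinch joins a full cell to a different cell, of degree $d$ say. In particular $m(Y)\geq1$, which settles the base of the induction. By Lemma~\ref{lem:standard}, we can choose \eqref{eq:standard} so that the full cell is represented by $c_t$, the other cell is represented by an element $c$ of
\[
L'=L\ast\gp{c_1}\ast\cdots\ast\gp{c_{t-1}},
\]
and $\lambda(c_t)=r^n$ and $\lambda(c)=r^d$ for some $r$. Put $z=c_t\,c^{-n/d}$. Then
\[
\pi_1\Gamma=L'\ast\gp{z},
\]
and $z$ has trivial image both in $F$ and in $Q(Y)$.

Let $Y'$ be obtained from $B$ by attaching only the first $t-1$ lollipops, so that its graph has fundamental group $L'$. Since $c_t$ represents a full cell, inclusion induces an isomorphism $E(Y')\to E(Y)$. So $Y'$ is a model of $\phi$ with the same short cells as $Y$ and one fewer full cell, and the inductive hypothesis applies to it.

As $\lambda(z)=1$ we have $\lambda(L')=\lambda(\pi_1\Gamma)$, which proves (1). For (2), let $g\in\ker\lambda$, and let $g'\in L'$ be its image under the retraction which kills $z$. Then $\lambda(g')=1$, so $g'$ is trivial in $Q(Y')$, and hence in $Q(Y)$. The elements $g$ and $g'$ have the same image in $Q(Y)$, which proves (2).
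\end{proof}

\subsection{The proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

Write $k=|X|$. The group $G$ maps onto $(\mathbb Z/n\mathbb Z)^k$, so $\rk G=k$. We may therefore apply the results above with $K=G$ and $\rho=k$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A generating $k$-tuple defines an epimorphism $\phi\colon E\to G$. We must find an isomorphism $\alpha\colon E\to F$ with $\phi=q\alpha$.

Let $Y$ be a maximal model of $\phi$, and consider the decomposition \eqref{eq:standard}. Suppose that some $c_j$ represents a short cell. Then a basis element of $E$ maps to a conjugate of a power of $R$, so $\widehat G=\gp{X;R}$ is generated by $k-1$ elements. By a theorem of Magnus, a group with $k$ generators and one relator which can be generated by $k-1$ elements is free \cite[Corollary~5.14.2]{MKS}. So $R$ is primitive \cite[Proposition~II.5.10]{LS}, contrary to our assumption. Hence every cell of $Y$ has degree $1$ or $n$.

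Since $q\lambda$ is surjective, each element of $X$ is a product of an element of $\lambda(\pi_1\Gamma)$ and finitely many conjugates of $R^{\pm n}$. After attaching finitely many lollipops of degree $n$, we may therefore assume that $\lambda(\pi_1\Gamma)=F$. The model remains maximal.

By the Principal Lemma there is a model $Y'$ of $\phi$, with graph $\Gamma'$, such that $\lambda\colon\pi_1\Gamma'\to F$ is an isomorphism. Then $k=\rk\Gamma'=k+m(Y')$, so $Y'$ has no full cells and $E(Y')=\pi_1\Gamma'$. The composite $E\to E(Y')\to F$ is the required isomorphism $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The stated condition clearly implies that $G'\cong G$. Conversely, let $\psi\colon G'\to G$ be an isomorphism, and let $q'\colon F(X')\to G'$ be the quotient map. A one-relator group has torsion exactly when its relator is a proper power \cite{KMS}, so $n'\geq2$. Comparing ranks now gives $|X'|=|X|$.

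Suppose that $R$ is not primitive. By Theorem~\ref{thm:A} there is an isomorphism $\alpha\colon F(X')\to F$ with $q\alpha=\psi q'$. Comparing kernels shows that $\alpha(R')^{n'}$ and $R^n$ have the same normal closure in $F$. Magnus proved that two such elements are conjugate up to inversion \cite[Proposition~II.5.8]{LS}. Neither $\alpha(R')$ nor $R$ is a proper power, so $n'=n$ and $\alpha(R')$ is conjugate to $R^{\pm1}$. This proves the last assertion, and composing $\alpha$ with an inner automorphism proves the first assertion in this case.

If $R'$ is not primitive then we argue in the same way with $\psi^{-1}$. If $R$ and $R'$ are both primitive then some isomorphism of the free groups takes $R'$ to $R$, and comparing abelianisations gives $n'=n$.
\end{proof}

\section{The subgroups of one-relator groups with torsion}
\label{sec:subgroups}

In this section we apply the second part of the Principal Lemma. We are now free to change the generating tuple, and this allows us to make all degrees divide $n$.

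\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $E$ be free of rank $\rho=\rk K$. Among all models of all epimorphisms $E\to K$, choose one with as many short cells as possible. Put it in the form given by Lemma~\ref{lem:standard}, and discard the lollipops of degree $n$. What remains is a model consisting of $B$ and lollipops labelled by $r_1^{d_1},\ldots,r_h^{d_h}$, where each $r_j$ is a conjugate of $R$ and $d_j<n$.

Replace each $d_j$ by $\gcd(d_j,n)$. This does not change the subgroup of $G$ generated by $q(r_j)^{d_j}$. So we obtain a maximal model $Y$ of a possibly different epimorphism $E\to K$, and all of its degrees divide $n$. We have
\[
Q(Y)=Q_0\ast\gp{c_1;c_1^{n/d_1}}\ast\cdots\ast\gp{c_h;c_h^{n/d_h}},
\]
where $Q_0=L$ if $B$ has no cells, and $Q_0=L/\ncl{v^n}$ otherwise.

We claim that the epimorphism $Q(Y)\to K$ is injective. Let $g\in\pi_1\Gamma$ satisfy $q\lambda(g)=1$, so that $\lambda(g)$ is a product of conjugates of $R^{\pm n}$. Attach lollipops of degree $n$ so that $\lambda(g)=\lambda(u)$ for some word $u$ in the representatives of the new cells. This gives a maximal model $Y^+$, and inclusion induces an isomorphism $Q(Y)\to Q(Y^+)$. By the Principal Lemma, $gu^{-1}$ is trivial in $Q(Y^+)$. So is $u$, and the claim follows.

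Finally, $\pi_1\Gamma$ has rank $\rho$, and its image in $F$ maps onto $K$ and so has rank at least $\rho$. Hence $\lambda$ is injective on $\pi_1\Gamma$. We take $H=\lambda(L)$, and $r=\lambda(v)$ if $B$ has a cell.
\end{proof}

\p{Subgroups of low rank}
Puder's \emph{primitivity rank} $\pi(R)$ is the least rank of a subgroup of $F$ which contains $R$ as a non-primitive element, and is infinite if there is no such subgroup \cite{Puder}. Louder--Wilton proved that every subgroup of the torsion-free group $\gp{X;R}$ of rank at most $\pi(R)$ is free or is conjugate into one of finitely many one-relator subgroups \cite{LW22}. In the presence of torsion we can identify the subgroups themselves.

\begin{corollary}\label{cor:lowrank}
Let $K$ be a finitely generated subgroup of $G=\gp{X;R^n}$ with $\rk K\leq\pi(R)$. Then either $K$ is a free product of cyclic groups, or $K$ is conjugate to $q(H)$ for some subgroup $H\leq F$ of rank $\pi(R)$ which contains $R$ as a non-primitive element. In the second case $q(H)$ is the quotient of $H$ by the normal closure of $R^n$ in $H$.
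\end{corollary}

\begin{proof}
Choose a subgroup $K'$ of least rank with $K\leq K'\leq G$, taking $K'=K$ if possible. Then $K'$ is compressed. If $K'$ is a free product of cyclic groups then so is $K$, by the Kurosh Subgroup Theorem. Otherwise the second case of Theorem~\ref{thm:C} holds for $K'$, and $r$ is not primitive in $H$. Hence
\[
\pi(R)\leq\rk H=\rk K'-h\leq\rk K'\leq\rk K\leq\pi(R).
\]
It follows that $h=0$ and $K=K'=q(H)$. We conjugate $r$ to $R$ to finish the proof.
\end{proof}

Since $R$ is not a proper power we have $\pi(R)\geq2$. So Corollary~\ref{cor:lowrank} includes Pride's theorem on two-generator subgroups.

\section{Some examples}
\label{sec:examples}

We finish with two examples. The first applies Theorem~\ref{thm:B} to relators for which Magnus's conjecture fails when $n=1$. It is a variant of the classical examples in \cite{MP,Zieschang}.

\begin{example}
Let $l\geq1$ and $X=\{a_1,\ldots,a_l,b\}$, and put
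\[
V=a_1^2\cdots a_l^2,\qquad R=Vb^5,\qquad R'=Vb^2Vb^3.
\]
In $\gp{X;R}$ introduce the generator $c=b^2$. The relator gives $b=(Vc^2)^{-1}$, and eliminating $b$ leaves the single relator $Vc^2Vc^3$. Hence $\gp{X;R}\cong\gp{X;R'}$.

The Whitehead graph of each word is a cycle with multiple edges, in which each letter is adjacent to its inverse. For $R$ all multiplicities are $1$, except that $b$ and $b^{-1}$ are joined by $4$ edges. For $R'$ all multiplicities are $2$, except that $b$ and $b^{-1}$ are joined by $3$ edges. In both graphs, a set of edges which separates a letter from its inverse has size at least the valence of that letter. By Whitehead's theorem \cite[Section~I.4]{LS}, both words have minimal length in their $\aut(F)$-orbits. Their lengths $2l+5$ and $4l+5$ differ, so Theorem~\ref{thm:B} gives
\[
\gp{X;R^n}\not\cong\gp{X;(R')^n}\qquad\text{for every }n\geq2.
\]
\end{example}

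The second example shows that the remaining hypotheses of Theorems~\ref{thm:A} and~\ref{thm:C} cannot be dropped.

\begin{example}\label{ex:hyp}
The pairs $(a,b)$ and $(a^2,b)$ both generate $\gp{a,b;a^5}$. Their images in $(\mathbb Z/5\mathbb Z)^2$ have determinants $1$ and $2$, while Nielsen moves preserve the determinant up to sign. So Theorem~\ref{thm:A} can fail when $R$ is primitive.

For $n\geq2$ the group $\gp{a,b;[a,b]^n}$ is a cocompact Fuchsian group, so it has a closed surface subgroup of finite index. This subgroup is torsion-free but not free. So Theorem~\ref{thm:C} can fail for finitely generated subgroups which are not compressed.
\end{example}

\begin{thebibliography}{KMS60}

\bibitem[ADS18]{ADS}
Y.~Antol\'in, W.~Dicks and Z.~\v{S}uni\'c, \emph{Left relatively convex subgroups}, Topological Methods in Group Theory, London Math. Soc. Lecture Note Ser. 451, Cambridge University Press, 2018, 1--18.

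\bibitem[AO96]{AO}
G.~N.~Arzhantseva and A.~Yu.~Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes \textbf{59} (1996), 350--355.

\bibitem[Bru76]{Brunner}
A.~M.~Brunner, \emph{A group with an infinite number of Nielsen inequivalent one-relator presentations}, J. Algebra \textbf{42} (1976), 81--84.

\bibitem[DG11]{DG}
F.~Dahmani and V.~Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. \textbf{21} (2011), 223--300.

\bibitem[DV96]{DV}
W.~Dicks and E.~Ventura, \emph{The group fixed by a family of injective endomorphisms of a free group}, Contemp. Math. 195, Amer. Math. Soc., 1996.

\bibitem[IS26]{IS}
V.~Ionin and A.~Semidetnov, \emph{On some more problems from the Kourovka Notebook}, arXiv:2608.29219.

\bibitem[KS05]{KS}
I.~Kapovich and P.~Schupp, \emph{Genericity, the Arzhantseva--Ol'shanskii method and the isomorphism problem for one-relator groups}, Math. Ann. \textbf{331} (2005), 1--19.

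\bibitem[KMS60]{KMS}
A.~Karrass, W.~Magnus and D.~Solitar, \emph{Elements of finite order in groups with a single defining relation}, Comm. Pure Appl. Math. \textbf{13} (1960), 57--66.

\bibitem[LNB25]{LNB}
M.~Linton and C.-F.~Nyberg-Brodda, \emph{The theory of one-relator groups: history and recent progress}, arXiv:2501.18306.

\bibitem[Log14]{Logan}
A.~D.~Logan, \emph{The JSJ-decompositions of one-relator groups with torsion}, arXiv:1412.5357.

\bibitem[LW17]{LW17}
L.~Louder and H.~Wilton, \emph{Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. \textbf{60} (2017), 604--612.

\bibitem[LW22]{LW22}
L.~Louder and H.~Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. \textbf{171} (2022), 547--594.

\bibitem[LS77]{LS}
R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[MKS66]{MKS}
W.~Magnus, A.~Karrass and D.~Solitar, \emph{Combinatorial group theory}, Interscience, 1966.

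\bibitem[MP71]{MP}
J.~McCool and A.~Pietrowski, \emph{On free products with amalgamation of two infinite cyclic groups}, J. Algebra \textbf{18} (1971), 377--383.

\bibitem[Pri77a]{PrideIso}
S.~J.~Pride, \emph{The isomorphism problem for two-generator one-relator groups with torsion is solvable}, Trans. Amer. Math. Soc. \textbf{227} (1977), 109--139.

\bibitem[Pri77b]{PrideSub}
S.~J.~Pride, \emph{The two-generator subgroups of one-relator groups with torsion}, Trans. Amer. Math. Soc. \textbf{234} (1977), 483--496.

\bibitem[Pud14]{Puder}
D.~Puder, \emph{Primitive words, free factors and measure preservation}, Israel J. Math. \textbf{201} (2014), 25--73.

\bibitem[Sta83]{Stallings}
J.~R.~Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[Zie70]{Zieschang}
H.~Zieschang, \emph{\"Uber die Nielsensche K\"urzungsmethode in freien Produkten mit Amalgam}, Invent. Math. \textbf{10} (1970), 4--37.

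\end{thebibliography}

\end{document}
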